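\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dH}{\mathbb{H}}
\newcommand{\bH}{\overline{\mathbb{H}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\UGW}{\mathrm{UGW}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\newcommand{\Sac}{\Sigma_{\mathrm{ac}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\veps}{\varepsilon}

\title{Location of the absolutely continuous spectrum\\ of Galton-Watson random trees}
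\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition, valid at almost every energy, for the adjacency operator of a supercritical Galton-Watson tree to have absolutely continuous spectrum. The offspring number $N$ need not be concentrated. We deduce that there is absolutely continuous spectrum whenever $\dE N^2<(\dE N)^3$. For the Poisson tree with mean $d$, we prove that there is absolutely continuous spectrum for every $d\geq1.45$, and that for large $d$ it fills the interval $[-d-1,d+1]$ and nothing else, up to an error $O(1/d)$ on the endpoints.
\end{abstract}

\section{Introduction}

At which energies does the adjacency operator of a random tree have absolutely continuous spectrum? The known positive answers concern trees whose degrees fluctuate little. We remove this restriction and obtain an exact criterion.

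\paragraph{Galton-Watson trees.} Let $N$ be a random variable with law $P$ on $\{0,1,\ldots\}$. We assume throughout that
$$d=\dE N>1,\qquad \dE N^2<\infty,\qquad P\text{ is not a Dirac mass}.$$
Let $K\in[2,\infty]$ be the supremum of the support of $P$, and let $\widehat N$ have law $\widehat P(j)=(j+1)P(j+1)/d$. We write $\GW(P)$ for the law of the Galton-Watson tree $\cT$ with root $o$ and offspring law $P$. If $P=\widehat{P_\star}$ and the root is given offspring law $P_\star$, we get the unimodular tree $\UGW(P_\star)$. The main examples are $P=\Poi(d)$, the local limit of Erd\H{o}s-R\'enyi graphs, and $P=\Bin(K,p)$ with $p<1$, which describes bond percolation on the $(K+1)$-regular tree.

\paragraph{Adjacency operator.} The adjacency operator $A$ of $\cT$ is almost surely essentially self-adjoint \cite[Proposition 7]{BLS}. Let $\mu_o^{\mathrm{ac}}$ be the absolutely continuous part of its spectral measure at $\delta_o$. There is a deterministic Borel set $\Sac\subset[-2\sqrt K,2\sqrt K]$ with the following property (Lemma \ref{lem:01}): almost surely on non-extinction, the density of $\mu_o^{\mathrm{ac}}$ is positive almost everywhere on $\Sac$ and vanishes almost everywhere outside. This set is the same for $\GW(P)$ and $\UGW(P_\star)$, so our results apply to both trees. We denote Lebesgue measure by $\ell$.

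\paragraph{Quantum percolation.} The first question is whether $\ell(\Sac)>0$. Keller \cite{Keller} proved this for leafless trees close to a fixed regular tree, and Bordenave \cite{Bordenave} allowed leaves. Arras and Bordenave \cite{AB} only required the relative fluctuations of $N$ to be small. Their main theorem treats Poisson and binomial laws with $d$ above an unspecified constant. It exhibits a subset of $\Sac$ which has measure of order $\sqrt d$ and dense complement. In the other direction, Becker and Oltman \cite{BO} recently showed that $\ell(\Sac)=0$ for $\Bin(K,p)$ when $p$ is slightly larger than $1/K$.

Our first result is an explicit sufficient condition.

\begin{theorem}\label{thm:exist}
We have $\ell(\Sac)>0$ in each of the following cases:
\begin{itemize}
\item[(i)] $\dE N^2<d^3$;
\item[(ii)] $P=\Poi(d)$ and $d\geq1.45$.
\end{itemize}
\end{theorem}

Condition (i) says that the relative variance of $N$ is less than $d-1$. For bond percolation it reads $K^2p^2>1+(K-1)p$. It therefore holds whenever $p\geq1.62/K$, and on the $3$-regular tree it holds for $p\geq0.641$.

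Two values have been proposed for the Poisson threshold. The value $e$ is considered plausible in \cite{AB}; it is the threshold for extended states at the single energy $0$, by Coste and Salez \cite{CS}. The physics literature \cite{Harris,EE} predicts about $1.42$. Theorem \ref{thm:exist}(ii) rules out the first value and comes within $0.03$ of the second.

Next, we locate $\Sac$.

\begin{theorem}\label{thm:edge}
Let $P=\Poi(d)$.
\begin{itemize}
\item[(i)] If $d>e$, then $\Sac$ contains almost every $E$ with $|E|<d/e-e/d$.
\item[(ii)] There are absolute constants $C,d_0$ such that for $d\geq d_0$, up to Lebesgue-null sets,
$$\Big\{|E|\leq d+1-\frac Cd\Big\}\subset\Sac\subset\Big\{|E|\leq d+1+\frac Cd\Big\}.$$
\end{itemize}
\end{theorem}

Thus the absolutely continuous spectrum does not stop near the edge $2\sqrt d$ of the semicircle law. It extends to $d+1$, and no exceptional set of positive measure has to be removed. There is a similar lower bound for percolation.

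\begin{theorem}\label{thm:bin}
There are absolute constants $c,d_0>0$ such that if $P=\Bin(K,p)$ with $p<1$ and $d=Kp\geq d_0$, then $\Sac$ contains almost every $E$ with $|E|\leq\min(cd,2\sqrt K)$.
\end{theorem}

In particular $\Sac$ is the whole of $[-2\sqrt K,2\sqrt K]$, up to a null set, when $K$ is large and $p\geq2/(c\sqrt K)$.

\paragraph{Anderson model.} For a random potential on the $(K+1)$-regular tree, Aizenman and Warzel \cite{AW} discovered that rare resonances create absolutely continuous spectrum far outside $[-2\sqrt K,2\sqrt K]$. Their criterion led to precise phase diagrams at small disorder (Drogin and Smart \cite{DS}) and at large degree (Aggarwal and Lopatto \cite{AL}). These works require the potential to have a density. We exploit the same mechanism, but our randomness is purely discrete, and the regularity has to be produced by the tree itself.

\section{Main results}

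\paragraph{Resolvent recursive equation.} Let $\dH$ be the open upper half-plane and $\bH=\dH\cup\dR$. A vertex $u$ has children $u1,\ldots,uN_u$. Let $\cT_u$ be the tree of its descendants, $A_u$ the adjacency operator of $\cT_u$, and $g_u(z)=\langle\delta_u,(A_u-z)^{-1}\delta_u\rangle$ for $z\in\dH$. We write $g=g_o$. The Schur complement formula gives
\begin{equation}\label{eq:rec}
g_u=-\Big(z+\sum_{i=1}^{N_u}g_{ui}\Big)^{-1},\qquad \Im g_u=|g_u|^2\Big(\Im z+\sum_{i=1}^{N_u}\Im g_{ui}\Big).
\end{equation}

We call $E\in\dR$ \emph{regular} if the following conditions hold: the limit $g(E)=\lim_{\eta\downarrow0}g(E+i\eta)$ exists and is finite almost surely; $\dE|g(E)|^{1/2}<\infty$; and $\pi^{-1}\arccos(E/(2\sqrt n))$ is irrational for every integer $n>E^2/4$. The Stieltjes transform $\gamma$ of a probability measure has finite boundary values almost everywhere, and $\ell(|\gamma|>t)\leq C/t$ for an absolute $C$; see \cite{AWbook}. By Fubini's theorem, almost every $E$ is regular. At a regular energy, \eqref{eq:rec} holds with $z=E$, and $g(E)\neq0$ almost surely. We define
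$$\Sac=\{E\text{ regular}:\ \dP(\Im g(E)>0)>0\}.$$
Since trees are bipartite, $g(-\bar z)=-\overline{g(z)}$, and $\Sac$ is symmetric.

\paragraph{Transfer matrices.} Let $v$ be in generation $k$, with ancestors $v_0=o,v_1,\ldots,v_k=v$. For $j<k$, the $j$-th \emph{side forest} of $v$ consists of the subtrees rooted at the children of $v_j$ other than $v_{j+1}$. Its \emph{potential} $w_j\in\bH$ is $z$ plus the sum of $g_u(z)$ over these children $u$.

We will often use the many-to-one formula. Consider a non-negative function of $\cT_v$ and of the $k$ side forests. The expectation of its sum over generation $k$ equals $d^k$ times its expectation when these $k+1$ objects are independent, $\cT_v$ has law $\GW(P)$, and each forest consists of $\widehat N$ independent $\GW(P)$ trees.

Let $w_0,w_1,\ldots$ be the potentials of independent such forests at a regular energy $E$. They are iid with the law of $E+\sum_{i=1}^{\widehat N}g_i(E)$, where the $g_i$ are iid copies of $g$. Set
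$$M(w)=\begin{pmatrix}0&-1\\1&w\end{pmatrix},\qquad M_k=M(w_0)\cdots M(w_{k-1}),\qquad \Lambda_k(E)=d^k\,\dE\big[\|M_k\|^{-1}\big],$$
where $\|\cdot\|$ is the Euclidean operator norm. By independence, $\Lambda_{k+l}\geq\Lambda_k\Lambda_l$. The central result of the paper is the following criterion.

\begin{theorem}\label{thm:main}
Let $E$ be regular with $|E|<2\sqrt K$. If $E\notin\Sac$, then $\Lambda_k(E)\leq1$ for all $k\geq1$. If $E\in\Sac$, then $\Lambda_k(E)\to\infty$ as $k\to\infty$.
\end{theorem}

No critical case is left undecided. Moreover, a single value of $k$ suffices to certify that $E\in\Sac$. The lower bounds in Theorems \ref{thm:edge} and \ref{thm:bin} use only $k=1$. Theorem \ref{thm:exist} follows by averaging $\log\Lambda_k$ over the energy. The upper bound in Theorem \ref{thm:edge} comes from the next estimate.

\begin{proposition}\label{prop:upper}
There are absolute constants $C_0,d_0$ such that if $P=\Poi(d)$ with $d\geq d_0$, and $E\geq d+1+C_0/d$ is regular, then $\sum_k\Lambda_k(E)<\infty$.
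\end{proposition}

\paragraph{Discussion.} Theorem \ref{thm:main} is modelled on the criterion of \cite{AW}, from which we borrow the idea of comparing resonances with a quantile of $\Im g$. To replace the density assumption, we observe that if $g(E)$ is real, then its law on the survival event is the stationary measure of a random walk on $\SL$. The Fourier decay theorem of Li \cite{Li} then applies. This is the only deep external result that we use.

Several other ideas have antecedents. The energy averaging is a sum rule in the style of Deift and Killip \cite{DK} and Killip and Simon \cite{KS}. The converse half of Theorem \ref{thm:main} is inspired by the study of harmonic measure in \cite{LPP}. Averages of M\"obius maps acting on $L^2$ were used for singular potentials in \cite{SVW,Bourgain} and for percolation in \cite{BO}. The Cauchy randomization of Section \ref{sec:upper} appears in \cite{DS}.

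We do not determine the nature of the singular spectrum. In particular, we do not prove that the spectrum is pure point beyond the edge, and we do not improve the bound of \cite{AB} on the total mass of $\mu_o^{\mathrm{ac}}$. The constant $1.45$ is not claimed to be optimal.

\paragraph{Organization of the rest of the paper.} Theorem \ref{thm:main} is proved in Section \ref{sec:main}, Theorem \ref{thm:exist} in Section \ref{sec:sum}, and Proposition \ref{prop:upper} in Section \ref{sec:upper}. Section \ref{sec:final} contains the proofs of Theorems \ref{thm:edge} and \ref{thm:bin}. The letters $c,C$ denote positive constants which may change from line to line. They never depend on $k$, and in Sections \ref{sec:upper} and \ref{sec:final} they are absolute.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Preliminaries}

Let $\varphi(x)=\dE x^N$ and let $\pi_e<1$ be the extinction probability. Recall that $\pi_e$ and $1$ are the only fixed points of $\varphi$ in $[0,1]$, and that $\varphi'(\pi_e)<1$.

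\begin{lemma}[Zero-one law]\label{lem:01}
If $E\in\Sac$, the events $\{\Im g(E)>0\}$ and $\{\cT\text{ is infinite}\}$ coincide almost surely. Consequently $\Sac$ has the property stated in the introduction.
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, $\dP(\Im g(E)=0)$ is a fixed point of $\varphi$, so it equals $\pi_e$ if $E\in\Sac$. As $g(E)$ is real for finite trees, the first claim follows. The density of $\mu_o^{\mathrm{ac}}$ is $\Im g(E)/\pi$, so Fubini's theorem gives the second claim for $\GW(P)$. For $\UGW(P_\star)$, apply \eqref{eq:rec} once more at the root. Finally $\|A\|\leq2\sqrt K$ when $K<\infty$.
\end{proof}

Let $w_0,\ldots,w_{k-1}\in\bH$ be arbitrary. Given $a$, put $\gamma_k=a$ and $\gamma_j=-1/(w_j+\gamma_{j+1})$. Whenever these numbers are finite, in particular when $a\in\dH$,
\begin{equation}\label{eq:cocycle}
M_k\binom a1=\Big(\prod_{j<k}\frac{-1}{\gamma_j}\Big)\binom{\gamma_0}1,\qquad D(a,b):=(-b,\,1)\,M_k\binom a1=(1-b\gamma_0)\prod_{j<k}\frac{-1}{\gamma_j}.
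\end{equation}
With $J=\mathrm{diag}(-1,1)$ we have $JM(w)^{\top}J=M(w)$. Hence $D(a,b)$ is unchanged when the sequence $(b,w_0,\ldots,w_{k-1},a)$ is reversed.

\begin{lemma}\label{lem:norm}
For every compact $\cK\subset\dH$ there is $C$ such that $C^{-1}\|M_k\|\leq|D(a,b)|\leq C\|M_k\|$ for all $a,b\in\cK$, all $k$ and all $w_j\in\bH$.
\end{lemma}

\begin{proof}
The upper bound is clear. By \eqref{eq:cocycle}, $D$ has no zero in $\dH^2$, and it is affine in each variable. An affine function $L$ without zero in $\dH$ satisfies $|L(a')|\leq(1+|a-a'|/\Im a)|L(a)|$ for $a\in\dH$. Thus $|D(a',b')|\leq C|D(a,b)|$ for $a',b'\in\{i,2i\}$. The entries of $M_k$ are fixed linear combinations of these four values.
\end{proof}

\subsection{Regularity of real solutions}

In this subsection and the next, $E\notin\Sac$ is regular and $|E|<2\sqrt K$. Thus $g=g(E)$ is real. Let $m$ be the standard Cauchy law, seen as a measure on the projective line $\dR\cup\{\infty\}$. For two measures, we write $\lambda\prec\nu$ if $\lambda\leq C\nu$ for some $C$. We use the following case of \cite[Theorem 1.5]{Li}.

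\begin{theorem}[Li]\label{thm:Li}
Let $\mu$ be a probability measure on $\SL$ whose support generates a Zariski dense subgroup, and such that $\int\|B\|^s\dd\mu(B)<\infty$ for some $s>0$. Let $\nu$ be its stationary probability measure on the projective line. There is $\veps>0$ such that, for all smooth real functions $\phi,\chi$ on the projective line with $\phi'\neq0$ on the support of $\chi$, we have $\int e^{i\xi\phi}\chi\,\dd\nu=O(|\xi|^{-\veps})$ as $|\xi|\to\infty$.
\end{theorem}

\begin{lemma}[Self-smoothing]\label{lem:smooth}
The law of $w_0$ is at least $c\,m$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $g$ conditioned on non-extinction.

\emph{Step 1: Fourier decay.} On non-extinction, choose uniformly a child of the root with an infinite subtree. Then $g=-1/(E+W+g')$, where $g'$ comes from the chosen child and $W$ is the sum over the other children. The variable $g'$ has law $\nu$ and is independent of $W$. Hence $\nu$ is stationary for the law $\mu$ of $M(E+W)$. Since $E$ is regular, $\dE|W|^{1/2}<\infty$.

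We check that $W$ is not constant. Fix $n\geq2$ with $P(n)>0$. If $P(0)>0$, the $n-1$ other children may all be leaves, or one of them may instead carry $n$ leaves, and this gives two different values. If $P(0)=0$, then $W$ is a sum of $N-1$ iid copies of $g\neq0$, and $N$ is not constant.

For $w\neq w'$, the matrices $M(w)^{-1}M(w')$ and $M(w')M(w)^{-1}$ are non-trivial upper and lower unipotent. They generate a Zariski dense subgroup, so Theorem \ref{thm:Li} applies. We obtain a non-zero, compactly supported measure $\kappa=\chi\nu\prec\nu$ on $\dR$ with $|\hat\kappa(\xi)|\leq C(1+|\xi|)^{-\veps}$. In particular $\kappa$ has no atoms.

\emph{Step 2: a continuous density.} Let $\iota(x)=-1/(E+x)$. Considering the event that the root has $n$ children, all with infinite subtrees, we see that
\begin{equation}\label{eq:dom}
P(n)>0,\ \ n\geq1,\ \ \lambda_1,\ldots,\lambda_n\prec\nu\quad\Longrightarrow\quad\iota_*(\lambda_1*\cdots*\lambda_n)\prec\nu.
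\end{equation}
Fix $n\geq2$ with $P(n)>0$ and $n>E^2/4$; this is possible since $|E|<2\sqrt K$. Let $\lambda\prec\nu$ be non-zero, compactly supported and in the Sobolev space $H^t(\dR)$. Then $\lambda*\kappa^{*(n-1)}$ lies in $H^{t+\veps}$ and has no atoms. Multiply it by a smooth cutoff which vanishes near $-E$ and leaves it non-zero, then push it forward by $\iota$. Both operations preserve the Sobolev regularity of compactly supported measures. By \eqref{eq:dom}, the result has the same properties as $\lambda$, with $t+\veps$ in place of $t$. Starting from $\kappa\in H^{-1}$, we reach $t>1/2$ in finitely many steps. Thus $\nu$ dominates a non-zero measure with a continuous density.

\emph{Step 3: spreading.} Let $O$ be the set of points of the projective line having a neighbourhood on which $m\prec\nu$. It is open, and non-empty by Step 2. By \eqref{eq:dom}, $x\in O$ implies $\iota(nx)\in O$. (For $x=\infty$, take $\lambda_1$ to be $m$ restricted to a neighbourhood of $\infty$, and $\lambda_2=\cdots=\lambda_n=\kappa$.) The map $x\mapsto\iota(nx)$ is conjugate to the rotation of angle $2\arccos(E/(2\sqrt n))$, which is irrational. So $O$ is the whole projective line, and $m\prec\nu$ by compactness.

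Finally $\dP(\widehat N=n-1)>0$. On this event $w_0$ is the sum of a copy of $g$ and an independent real variable. Bounded translations change $m$ by bounded factors, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:contract}
There is $c>0$ such that $\dP(\|M_{k+4}u\|\leq1/2)\geq c\,\dE\|M_k\|^{-1}$ for all $k$ and all unit vectors $u\in\dR^2$.
\end{lemma}

\begin{proof}
The entries $(1,1)$, $(1,2)$, $(2,1)$ of $M(s_1)M(s_2)M(s_3)$ are $-s_2$, $1-s_2s_3$, $s_1s_2-1$. So this product defines a diffeomorphism from $\{s_2\neq0\}$ onto $\{B\in\SL:B_{11}\neq0\}$. Any $B\in\SL$ satisfies $(BM(s)^{-1})_{11}\neq0$ for $s$ in some interval. By Lemma \ref{lem:smooth}, the law of $B=M(w_k)\cdots M(w_{k+3})$ therefore dominates a multiple of Haar measure near every point, hence on every compact set. It follows that the law of $Bu$ dominates $c$ times Lebesgue measure on the annulus $1/8\leq\|y\|\leq1/4$, uniformly in $u$.

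Let $\alpha$ be the angle between $y$ and the direction most contracted by $M_k$. We have $\|M_ky\|\leq\|y\|(1+\|M_k\||\sin\alpha|)$. On the annulus this is at most $1/2$ when $|\sin\alpha|\leq\|M_k\|^{-1}$. We conclude by the independence of $B$ and $M_k$.
\end{proof}

\subsection{Resonances}

We prove the first claim of Theorem \ref{thm:main}. Suppose that $\Lambda_k(E)>1$ for some $k$. By supermultiplicativity $\Lambda_k(E)$ is unbounded. Lemma \ref{lem:contract} then gives $n$ such that
\begin{equation}\label{eq:three}
d^n\,\dP(\|M_nu\|\leq1/2)\geq3\quad\text{for all unit vectors }u\in\dR^2.
\end{equation}
Let $Z_n$ be the size of generation $n$, and fix $\delta\in(0,1)$ with $\delta\,\dE Z_n^2\leq1$.

For $v$ in generation $n$, let $M_v(z)=M(w_0)\cdots M(w_{n-1})$ be built from the side forests of $v$, and set
$$Y_v=\frac{\Im g_v}{1+|g_v|^2},\qquad R_v=\frac1{\sqrt{1+|g_v|^2}}\Big\|M_v\binom{g_v}1\Big\|.$$
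Define $Y_o$ in the same way. By \eqref{eq:rec}, $\Im g_o\geq\Im g_v\prod_{j<n}|g_{v_j}|^2$. With \eqref{eq:cocycle}, this reads
\begin{equation}\label{eq:Y}
Y_o(z)\geq Y_v(z)/R_v(z)^2.
\end{equation}

Let $z=E+i\eta$ with $\eta>0$. As $Y_o(z)>0$, there is $y>0$ with $\dP(Y_o(z)>y)\leq\delta\leq\dP(Y_o(z)\geq y)$. Mark $v$ if $Y_v(z)>y$. If $Y_v(z)=y$, mark it using an independent coin, chosen so that the total probability of being marked is $\delta$. Call $v$ \emph{resonant} if it is marked and $R_v(E)\leq1/2$.

The mark of $v$ and $g_v(E)$ depend only on $\cT_v$ and the coin. By the many-to-one formula and \eqref{eq:three}, the expected number of resonant vertices is at least $3\delta$. The expected number of pairs of marked vertices is at most $\delta^2\dE Z_n^2\leq\delta$. By Bonferroni's inequality, a resonant vertex exists with probability at least $2\delta$.

If $v$ is resonant and $R_v(z)<1$, then $Y_o(z)>y$ by \eqref{eq:Y}. Therefore
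$$2\delta\leq\delta+\dP\big(\text{some $v$ in generation $n$ has }R_v(E)\leq1/2\text{ and }R_v(E+i\eta)\geq1\big).$$
The last probability tends to $0$ as $\eta\downarrow0$, since $R_v(E+i\eta)\to R_v(E)$ almost surely. This is a contradiction.

\subsection{Conservation of the current}

We now prove the second claim. Let $E\in\Sac$, and let $a,b$ be independent copies of $g(E)$, independent of the $w_j$. Put
$$\tau_k=\frac{\Im a\,\Im b}{|D(a,b)|^2},\qquad p_j=\frac{\Im\gamma_{j+1}}{\Im w_j+\Im\gamma_{j+1}}\in[0,1],$$
with $\tau_k=0$ if $\Im a\,\Im b=0$, and $p_j=0$ if $\Im\gamma_{j+1}=0$. For $k=0$ we have $D=1-ab$. The bound $|1-ab|\geq|a|(\Im a/|a|^2+\Im b)$ shows that $\tau_0\leq1/4$, and $\dE\tau_0>0$ since $E\in\Sac$. From \eqref{eq:cocycle} and $\Im\gamma_j=|\gamma_j|^2(\Im w_j+\Im\gamma_{j+1})$, we get
\begin{equation}\label{eq:tau}
\tau_k=\frac{\Im\gamma_0\,\Im b}{|1-b\gamma_0|^2}\prod_{j<k}p_j\leq\frac14\prod_{j<k}p_j.
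\end{equation}

Let $\dQ_k$ be the measure on sequences $(b,w_0,\ldots,w_{k-1},a)$ with density $d^k\tau_k/\dE\tau_0$. The ratios $\Im g_i/\sum_l\Im g_l$ over the children of the root add up to one when $\Im g>0$. So the many-to-one formula gives, for every $\Phi\geq0$,
$$d\,\dE[p_{k-1}\Phi(\gamma_{k-1})]=\dE[\Phi(g);\Im g>0].$$
By \eqref{eq:tau}, replacing $(w_{k-1},a)$ by $\gamma_{k-1}$ therefore maps $\dQ_k$ to $\dQ_{k-1}$. In particular $\dQ_k$ is a probability measure. It is invariant under reversal, so replacing $(b,w_0)$ by $-1/(w_0+b)$ also maps $\dQ_k$ to $\dQ_{k-1}$. We draw two consequences. Under $\dQ_k$, the variables $a$ and $b$ have a common law on $\dH$ which does not depend on $k$. Also, each block $(p_j,\ldots,p_{j+l-1})$ has the law of $(p_0,\ldots,p_{l-1})$ under $\dQ_l$.

The equality $p_j=1$ forces $\Im w_j=0$, and $\dP(\Im w_j=0)=\varphi'(\pi_e)/d$ by Lemma \ref{lem:01}. Hence
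$$\dQ_l(p_0=\cdots=p_{l-1}=1)\leq\frac{\varphi'(\pi_e)^l}{4\dE\tau_0}\xrightarrow[l\to\infty]{}0.$$
Choose $l$ and $\veps\in(0,1)$ with $\dQ_l(p_0\cdots p_{l-1}>1-\veps)\leq1/8$. Choose a compact $\cK\subset\dH$ with $\dQ_0(b\notin\cK)\leq1/8$. Let $n=\lfloor k/l\rfloor$, and apply Markov's inequality to the number of blocks, among $n$ disjoint ones, whose product exceeds $1-\veps$. We find that the event
$$\Omega=\{a,b\in\cK,\ \tau_k\leq(1-\veps)^{n/2}\}$$
has $\dQ_k$-probability at least $1/2$. On $\Omega$, Lemma \ref{lem:norm} gives $\|M_k\|^{-1}\geq c\sqrt{\tau_k}\geq c\,\tau_k(1-\veps)^{-n/4}$. Thus $\Lambda_k(E)\geq c(1-\veps)^{-n/4}\to\infty$. \qed

\section{Sum rules and proof of Theorem \ref{thm:exist}}\label{sec:sum}

For $R>0$, consider the two probability measures on $[-2R,2R]$ given by
$$\rho_1(\dd E)=\frac{\sqrt{4R^2-E^2}}{2\pi R^2}\,\dd E,\qquad\rho_2(\dd E)=\frac{E^2}{R^2}\,\rho_1(\dd E).$$

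\begin{lemma}[Sum rules]\label{lem:sum}
Consider a locally finite rooted tree whose adjacency operator $A$ is essentially self-adjoint. Suppose that the root has $n$ children and $n'$ grandchildren, and let $\gamma(z)=\langle\delta_o,(A-z)^{-1}\delta_o\rangle$. Then $-\int\log|\gamma|\,\dd\rho_i\leq X_i$ for $i=1,2$, where
$$X_1=\log R-\frac12+\frac n{2R^2},\qquad X_2=\log R+\frac14-\frac n{R^2}+\frac{n^2+2n'}{4R^4}.$$
\end{lemma}

\begin{proof}
Let $U_i(x)=\int\log|x-E|\,\rho_i(\dd E)$ and
$$V_1(x)=\log R-\frac12+\frac{x^2}{4R^2},\qquad V_2(x)=\log R+\frac14-\frac{x^2}{2R^2}+\frac{x^4}{8R^4}.$$
The even function $V_i-U_i$ vanishes on $[-2R,2R]$ and increases on $[2R,\infty)$. Indeed, by scaling take $R=1$. Then $U_1(0)=-1/2$ and $U_2(0)=1/4$. The Stieltjes transform of the semicircle law gives $U_1'(x)=(x-\sqrt{(x^2-4)_+})/2$ and $U_2'(x)=x^2U_1'(x)-x$ for $x\geq0$.

Suppose first that the tree is finite, and let $A'$ be $A$ with the root deleted. Then $|\gamma(E)|=|\det(E-A')/\det(E-A)|$. By interlacing, we can match the eigenvalues of $A'$ with distinct eigenvalues of $A$ of larger or equal modulus. Hence $\Tr(V_i-U_i)(A)\geq\Tr(V_i-U_i)(A')$, that is,
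$$-\int\log|\gamma|\,\dd\rho_i=\Tr U_i(A)-\Tr U_i(A')\leq\Tr V_i(A)-\Tr V_i(A').$$
Counting closed walks which visit the root gives $\Tr A^2-\Tr A'^2=2n$ and $\Tr A^4-\Tr A'^4=2n^2+4n'$. So the right-hand side equals $X_i$.

In general, let $\gamma^{(r)}$ correspond to the ball of radius $r$. By strong resolvent convergence, $\log\gamma^{(r)}\to\log\gamma$ pointwise in $\dH$. These holomorphic functions have imaginary parts in $[0,\pi]$, so they are Poisson integrals of boundary values which are bounded in $L^2(m)$. The boundary values therefore converge weakly in $L^2(m)$. As $\rho_i$ has a bounded density with respect to $m$, the inequality passes to the limit.
\end{proof}

We allow a change of measure on the side forests. Let $Q$ be a law on forests with finite relative entropy $H(Q)$ with respect to the law of a side forest. Under $Q$, let $\hat n$ be the number of trees and $\hat n'$ the total number of children of their roots. Let $\bar X_i$ be obtained from $X_i$ by replacing $n$, $n^2$ and $n'$ by $\dE_Q(1+\hat n)$, $\dE_Q(1+\hat n)^2$ and $\dE_Q(1+\hat n+\hat n')$.

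\begin{lemma}\label{lem:tilt}
If $R^2\leq K$ and $\log d>H(Q)+\bar X_i$ for some $i\in\{1,2\}$, then $\ell(\Sac)>0$.
\end{lemma}

\begin{proof}
Suppose that $\ell(\Sac)=0$. Draw the $k$ side forests independently with law $Q$. By Theorem \ref{thm:main} and Jensen's inequality, for $\rho_i$-almost every $E$,
\begin{equation}\label{eq:jensen}
0\geq\log\Lambda_k(E)\geq k\log d-kH(Q)-\dE_Q\log\|M_k\|.
\end{equation}
Fix an integer $L>R^2$. The resolvent $a(E)=(-E+i\sqrt{4L-E^2})/(2L)$ at the root of the $L$-ary tree stays in a compact subset of $\dH$ for $|E|\leq2R$. Form a tree rooted at $v_0$ from a path $v_0,\ldots,v_{k-1}$ carrying the side forests, by attaching one $L$-ary tree below $v_0$ and another below $v_{k-1}$. Let $\gamma_j'$ be the resolvent at the root of the subtree of $v_j$. By Lemma \ref{lem:norm} and \eqref{eq:cocycle},
$$\|M_k\|\leq C|D(a,a)|=C\prod_{j<k}|\gamma_j'|^{-1}.$$
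Apply Lemma \ref{lem:sum} to each factor. The expectation of $X_i$ is $\bar X_i$ for $1\leq j\leq k-3$, and it is bounded for the three other indices. Hence $\int\dE_Q\log\|M_k\|\,\dd\rho_i\leq k\bar X_i+C$. Integrating \eqref{eq:jensen} against $\rho_i$ and letting $k\to\infty$ gives $\log d\leq H(Q)+\bar X_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
(i) Let $Q$ be the original law, and take $R^2=1+\dE\widehat N=\dE N^2/d\leq K$. Then $H(Q)=0$ and $\bar X_1=\log R$. The inequality $d>R$ is our assumption.

(ii) If $d\geq1.62$, then $\dE N^2=d^2+d<d^3$ and (i) applies. Let $1.45\leq d\leq1.62$. Under $Q$, let the number of trees and the offspring numbers of their roots be independent with law $\Poi(1.3)$. Later generations keep the law $\Poi(d)$. Then
$$H(Q)=2.3\,\big(1.3\log(1.3/d)+d-1.3\big),$$
and the three expectations which define $\bar X_2$ are $2.3$, $6.59$ and $3.99$. With $R^2=13/6$,
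$$\bar X_2=\frac12\log\frac{13}6+\frac14-\frac{13.8}{13}+\frac{131.13}{169}<0.351.$$
The function $d\mapsto\log d-H(Q)$ is concave. It exceeds $0.353$ at $d=1.45$ and $0.404$ at $d=1.62$. So Lemma \ref{lem:tilt} applies on the whole interval.
\end{proof}

\section{Proof of Proposition \ref{prop:upper}}\label{sec:upper}

In this section $P=\widehat P=\Poi(d)$ and $E\geq d\geq d_0$, where $d_0$ is a large absolute constant. The energy $E$ is regular, and $z=E+i\eta$ with $0\leq\eta\leq E$. Let $S=\sum_{i=1}^Ng_i(z)$, so that $g=-1/(z+S)$ and $w_j$ has the law of $z+S$.

Put $\theta=2/E$. A vertex $u$ is \emph{large} if $|g_u|>\theta$, and it is a \emph{hub} if $N_u>E^2/8$. Let $q=\dP(|g|>\theta)$ and $h=\dP(N>E^2/8)$. By Chernoff's bound, $h\leq e^{-E^2/10}$. Let $G$ be the event that the root is not a hub and has no large child. Then
\begin{equation}\label{eq:G}
\dP(G^c)\leq h+dq,\qquad\text{and on }G,\quad|S|\leq E/4,\quad|g|\leq4/(3E).
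\end{equation}

For $w\in\bH$, its \emph{Cauchy randomization} is $\tilde w=\Re w+\zeta\,\Im w$, where $\zeta$ is an independent variable with law $m$. By the Poisson formula, $\dE\Phi(\tilde w)=\Phi(w)$ if $\Phi$ is bounded and continuous on $\bH$ and holomorphic in $\dH$. For $\xi\geq0$, put
$$\psi(\xi)=\dE(1-\Re e^{i\xi g})=\tfrac12\dE|1-e^{i\xi\tilde g}|^2.$$
Then $|\dE e^{i\xi S}|=e^{-d\psi(\xi)}$ and $\sqrt{\psi(|\xi-\xi'|)}\leq\sqrt{\psi(\xi)}+\sqrt{\psi(\xi')}$.

\subsection{Anti-concentration}

\begin{lemma}\label{lem:anti}
There are absolute constants $c_1,C_1>0$ such that if $q\leq d^{-2}$, then:
\begin{itemize}
\item[(i)] $\psi(\xi)\geq c_1$ for all $\xi\geq\Xi:=\exp(C_1\log^2E)$;
\item[(ii)] $\dP(|S+w|\leq E^{-43})\leq d^{-25}$ for all $w\in\bH$.
\end{itemize}
\end{lemma}

\begin{proof}
Call $s>0$ \emph{admissible} if there is an exchangeable pair $(S,S')$ of copies of $S$ with $\dE|S-S'|^2=s^2$ and $\dE|S-S'|^4\leq4s^4$. We will use that a sum $Z$ of $\Poi(\lambda)$ iid copies of a symmetric complex variable $\Delta$ satisfies
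\begin{equation}\label{eq:cp}
\dE|Z|^2=\lambda\dE|\Delta|^2,\qquad\dE|Z|^4\leq\lambda\dE|\Delta|^4+3(\dE|Z|^2)^2.
\end{equation}

\emph{Step 1: a first scale.} If $|S|\leq E/2$, then $1/(2E)\leq|g|\leq\theta$. By \eqref{eq:G} this has probability at least $31/32$. Hence $s_0^2:=2d\,\dE[|g|^2;|g|\leq\theta]\geq d/(4E^2)\geq\theta^2$. Obtain $S'$ from $S$ by resampling the Poisson process of the terms with $|g_i|\leq\theta$. By \eqref{eq:cp}, $s_0$ is admissible.

\emph{Step 2: from one scale to the next.} Let $s$ be admissible, put $t=s/E^2$, and let $\Omega=\{|S|,|S'|\leq E/2\}$. Then $\dP(\Omega^c)\leq1/16$. Define $g=-1/(z+S)$. Define $g'=-1/(z+S')$ on $\Omega$ and $g'=g$ on $\Omega^c$. The pair $(g,g')$ is exchangeable, and $\Delta=g-g'=(S-S')gg'\IND_\Omega$. On $\Omega$ we have $1/4\leq E^2|gg'|\leq4$. By Cauchy-Schwarz, $\dE[|S-S'|^2;\Omega^c]\leq s^2/2$. Therefore
\begin{equation}\label{eq:Delta}
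t^2/32\leq\dE|\Delta|^2\leq16t^2,\qquad\dE|\Delta|^4\leq2^{10}t^4\leq2^{20}(\dE|\Delta|^2)^2.
\end{equation}
For $2^{20}\leq\lambda\leq d$, build a new pair of copies of $S$ from $\Poi(\lambda)$ independent copies of $(g,g')$ and $\Poi(d-\lambda)$ terms common to both sums. By \eqref{eq:cp}, $(\lambda\dE|\Delta|^2)^{1/2}$ is admissible. So every number in $[a_-t,a_+t]$ is admissible, where $a_-=2^{12}$ and $a_+=\sqrt d/6$. By induction, so is every number in $s_0E^{-2j}[a_-^j,a_+^j]$, for each $j\geq0$.

\emph{Step 3: frequencies.} For $y\in\bH$ we have $|1-e^{iy}|^2\leq2(1-\Re e^{iy})$. Consequently, if $y,y'\in\bH$ and $|y-y'|\leq1$,
$$(1-\Re e^{iy})+(1-\Re e^{iy'})\geq c|y-y'|^2.$$
With $\Delta$ as in Step 2, this gives $\psi(\xi)\geq c\,\dE[|\xi\Delta|^2-|\xi\Delta|^4]$. At $\xi=2^{-8}/t$, the expectation is at least $2^{-22}$ by \eqref{eq:Delta}. So there is $c_1>0$ such that for all $j\geq0$,
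\begin{equation}\label{eq:gaps}
\psi\geq c_1\ \text{ on }\ [(a_-/a_+)^j\,\Xi_j,\ \Xi_j],\qquad\text{where }\ \Xi_j=\frac{2^{-8}E^2}{s_0}\Big(\frac{E^2}{a_-}\Big)^j\leq E^{3+2j}.
\end{equation}
For $j\geq2\log_2E$ we have $(a_-/a_+)^j\leq E^{-2}$, so consecutive intervals overlap. This proves (i).

\emph{Step 4: concentration function.} Let $B=\{\xi\geq0:\psi(\xi)<c_1/4\}$, and let $\beta_j$ be the supremum of $\ell(B\cap I)/\Xi_j$ over intervals $I$ of length $\Xi_j$. Let $j\geq4$, so that $(a_-/a_+)^j\leq d^{-3/2}$. We have $\psi(|\xi-\xi'|)<c_1$ for $\xi,\xi'\in B$. By \eqref{eq:gaps}, $B\cap I$ thus has diameter at most $d^{-3/2}\Xi_j$. As $d^{-3/2}\Xi_j\geq\Xi_{j-1}$, this set is covered by at most $2d^{-3/2}\Xi_j/\Xi_{j-1}$ intervals of length $\Xi_{j-1}$. Hence $\beta_j\leq2d^{-3/2}\beta_{j-1}$, and $\beta_{20}\leq2^{17}d^{-51/2}$.

We conclude as in Esseen's inequality. The real part of $\Phi(y)=\int_0^1(1-\xi)e^{i\xi y}\dd\xi$ is non-negative on $\dR$, hence on $\bH$. It is at least $c$ when $|y|\leq1$. Since $\Xi_{20}\leq E^{43}$,
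$$\dP(|S+w|\leq E^{-43})\leq C\,|\dE\Phi(\Xi_{20}(S+w))|\leq C\int_0^1e^{-d\psi(\xi\Xi_{20})}\dd\xi\leq C(\beta_{20}+e^{-c_1d/4})\leq d^{-25}.\qedhere$$
\end{proof}

\subsection{Large vertices are rare}

\begin{lemma}\label{lem:rare}
At $z=E$, we have $q\leq e^{-E}$.
\end{lemma}

\begin{proof}
Let $\theta'=3/(2E)$ and $q'=\dP(|g|>\theta')\geq q$. We first show that, for $0<\eta\leq E$,
\begin{equation}\label{eq:boot}
q\leq d^{-30}\quad\Longrightarrow\quad q'\leq e^{-E}.
\end{equation}
Let $k=24$. With probability at least $1-d^kh-d^{k+2}q^2$, no vertex of generation less than $k$ is a hub or has two large children. Suppose that this holds and that $|g_o|>\theta'$. By \eqref{eq:G}, there is a path $v_0=o,v_1,\ldots,v_k$ such that $v_{j+1}$ is the only large child of $v_j$. Its side potentials satisfy $|w_j|\geq3E/4$.

We have $g_{v_{j+1}}=-w_j-1/g_{v_j}$ and $|1/g_o|\leq2E/3$. By induction, $|g_{v_j}|\geq E/12$ for $j\geq1$. Define $u_1=-w_0$ and $u_{j+1}=-w_j-1/u_j$. Then $|u_j|\geq E/2$ and $\Im u_j\leq0$. Moreover $|g_{v_1}-u_1|\leq E$ and $|g_{v_{j+1}}-u_{j+1}|\leq24E^{-2}|g_{v_j}-u_j|$. Therefore
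$$|w_{k-1}+1/u_{k-1}+g_{v_k}|=|g_{v_k}-u_k|\leq E(24/E^2)^{23}\leq E^{-43}.$$
In the many-to-one formula, $w_{k-1}$ is independent of $g_{v_k}$ and of $u_{k-1}$, and $1/u_{k-1}+g_{v_k}\in\bH$. Since $v_k$ is large, Lemma \ref{lem:anti}(ii) bounds the expected number of such paths by $d^k\cdot q\cdot d^{-25}=q/d$. Altogether
$$q'\leq d^{24}h+d^{26}q^2+q/d\leq d^{24}h+q'/2,$$
and \eqref{eq:boot} follows.

Now take $\eta_n=2E/n$ for $n\geq2$. At $\eta_2=E$ we have $q=0$. The resolvent identity gives
$$|g(E+i\eta_{n+1})-g(E+i\eta_n)|\leq\frac1{\eta_{n+1}}-\frac1{\eta_n}=\theta-\theta'.$$
So the value of $q$ at $\eta_{n+1}$ is at most the value of $q'$ at $\eta_n$. As $e^{-E}\leq d^{-30}$, \eqref{eq:boot} shows by induction that $q\leq e^{-E}$ at every $\eta_n$. Let $n\to\infty$.
\end{proof}

\subsection{The transfer operator}

We finish the proof of Proposition \ref{prop:upper}. From now on $z=E\geq d+1+C_0/d$. By Lemma \ref{lem:rare}, Lemma \ref{lem:anti} applies and $\dP(G^c)\leq2de^{-E}$.

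\emph{Step 1: reduction to an operator norm.} Let $\sigma$ be the law of $E+\tilde S$, and let $\tilde M_k$ be the product built from the independent Cauchy randomizations $\tilde w_j$. By Lemma \ref{lem:norm}, $1/D(i,i)$ is a bounded holomorphic function of each $w_j$. It is thus the average of its values at the $\tilde w_j$. Using Lemma \ref{lem:norm} twice more, we get $\dE\|M_k\|^{-1}\leq C\,\dE\|\tilde M_k\|^{-1}$.

For $B\in\SL$, acting on $\dR$ as a M\"obius map, define a unitary operator on $L^2(\dR)$ by $(U_B\phi)(t)=\phi(Bt)/|B_{21}t+B_{22}|$. We have $U_BU_{B'}=U_{B'B}$. The unit vector $\phi_0(t)=(\pi(1+t^2))^{-1/2}$ satisfies $U_B\phi_0\geq\phi_0/\|B\|$ pointwise. Hence, with $T=\int U_{M(w)}\sigma(\dd w)$,
\begin{equation}\label{eq:LT}
\Lambda_k(E)\leq Cd^k\langle\phi_0,T^k\phi_0\rangle\leq Cd^k\|T^k\|.
\end{equation}

\emph{Step 2: typical potentials.} Let $y=\dE[\Im g;|g|\leq\theta]$. By \eqref{eq:rec}, $y\leq\theta^2dy+\theta\,\dP(G^c)$, so $y\leq\dP(G^c)$. Let $G'=G\cap\{|\tilde S-\Re S|\leq1/E\}$. Since $\dP(|\zeta|>t)\leq1/t$, we have $\dP(G\setminus G')\leq Edy$. Thus $\dP(G'^c)\leq e^{-E/2}$. Split $\sigma=\sigma_0+\sigma_1$ according to $G'$ and its complement, and split $T=T_0+T_1$ accordingly. Then $\|T_0\|\leq1$ and $\|T_1\|\leq e^{-E/2}$.

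Let $S_*=\sum_i|g_i|\IND_{|g_i|\leq\theta}$. We have $\dE S_*\leq2$ and $\dE S_*^2\leq5$, and $|S|\leq S_*\leq E/4$ on $G$. We use the inequality $1/(E-t)\leq1/E+t/E^2+2t^2/E^3$ for $0\leq t\leq E/2$. It gives first $\dE[|g|;|g|\leq\theta]\leq1/E+C/E^2$, hence $\dE S_*\leq1+C/E$. It then gives
$$\rho:=\int\frac{\sigma_0(\dd w)}{|w|-\theta}\leq\dE\Big[\frac1{E-S_*-3/E};G\Big]\leq\frac1E+\frac1{E^2}+\frac C{E^3}.$$
This bound decreases in $E$. At $E=d+1+C_0/d$ we have $E^2-d(E+1)\geq C_0$. Choosing $C_0$ large, we obtain
\begin{equation}\label{eq:rho}
d\rho\leq1-d^{-2}.
\end{equation}

\emph{Step 3: low frequencies.} Let $\Pi$ be the orthogonal projection on frequencies $|\xi|\leq\Xi$. Let $\phi_1,\phi_2$ be unit vectors in its range, so that $\|\phi_i\|_\infty\leq\sqrt\Xi$. Let $B\in\SL$ with $r=|B_{21}|\geq1$. For suitable $t_0,t_1\in\dR$ we have $B(t_0+t)=t_1-1/(r^2t)$. Hence
$$|\langle\phi_2,U_B\phi_1\rangle|\leq\frac1r\int\Big|\phi_2(t_0+t)\,\phi_1\Big(t_1-\frac1{r^2t}\Big)\Big|\frac{\dd t}{|t|}\leq C\,\Xi\,\frac{1+\log r}r.$$
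Here we used the sup norms on $r^{-2}\leq|t|\leq1$, Cauchy-Schwarz on $|t|>1$, and the substitution $t\mapsto1/(r^2t)$ on $|t|<r^{-2}$.

Take $B=M(w_0)\cdots M(w_{n-1})$ with all $w_j$ in the support of $\sigma_0$. Then $B_{21}=\prod_{j<n-1}(w_j+\gamma_{j+1})$, where $\gamma_{n-1}=0$ and $\gamma_j=-1/(w_j+\gamma_{j+1})$. By induction $|\gamma_j|\leq\theta$. So $1\leq\prod_{j<n-1}(|w_j|-\theta)\leq r\leq(2E)^n$. Integrating over the $w_j$ gives
\begin{equation}\label{eq:low}
\|\Pi T_0^n\Pi\|\leq C\,\Xi\,n\rho^{n-1}\log E,\qquad n\geq1.
\end{equation}

\emph{Step 4: end of proof.} We have $(T_0\phi)(t)=\int(U_{M(0)}\phi)(t+w)\,\sigma_0(\dd w)$. Thus $T_0$ is a unitary operator followed by a Fourier multiplier. By Lemma \ref{lem:anti}(i),
$$\|(1-\Pi)T_0\|\leq\delta:=e^{-c_1d}+e^{-E/2}\leq1/(2d).$$
In $T_0^k$, write each factor as $\Pi T_0+(1-\Pi)T_0$, and group the terms according to the first and last occurrences of $\Pi T_0$. This gives
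$$\|T_0^k\|\leq\delta^k+\sum_{\substack{i,j,n\geq0\\ i+j+n=k-1}}\delta^{i+j}\|\Pi T_0^n\Pi\|.$$
By \eqref{eq:rho} and \eqref{eq:low}, $W:=\sum_{k\geq0}d^k\|T_0^k\|\leq Cd^6\,\Xi\log E$. Since $\Xi=\exp(C_1\log^2E)$ and $E\geq d\geq d_0$, we have $d\|T_1\|W<1$. Expanding $(T_0+T_1)^k$, we conclude that
$$\sum_kd^k\|T^k\|\leq W\sum_{j\geq0}(d\|T_1\|W)^j<\infty.$$
By \eqref{eq:LT}, this proves the proposition. \qed

\section{From the criterion to spectral intervals}\label{sec:final}

For real $x$, let
$$f(x)=\|M(x)\|^{-1}=\frac{\sqrt{x^2+4}-|x|}2=e^{-\operatorname{arsinh}(|x|/2)},\qquad F(x)=f(1/x).$$
The function $f$ decreases in $|x|$, and $f(x)=s$ if and only if $|x|=1/s-s$. We will use
\begin{equation}\label{eq:f}
f(x+y)\geq f(x)f(y),\qquad f(x)\geq1-F(x),\qquad\frac1{|x|}-\frac1{|x|^3}\leq f(x)\leq\frac1{|x|}.
\end{equation}
The first inequality follows from the subadditivity of $\operatorname{arsinh}$ on $[0,\infty)$. With $s=f(x)$, the second reduces to $(2-s)(1+s)\geq1$. The third follows from $f=1/(|x|+f)$.

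In the lower bounds below, $E\notin\Sac$ is regular with $|E|<2\sqrt K$, and we show that $|E|$ must be large. The variable $g=g(E)$ is real, and Theorem \ref{thm:main} gives $\Lambda_1=d\,\dE f(w_0)\leq1$.

\subsection{Proof of Theorem \ref{thm:edge}}

For the Poisson law, $w_0$ has the law of $E+\sum_{i=1}^Ng_i=-1/g$. Hence $\Lambda_1=d\,\dE F(g)$.

\emph{Proof of (i).} By \eqref{eq:f},
$$\Lambda_1\geq df(E)\,\dE\prod_{i=1}^N(1-F(g_i))=df(E)e^{-\Lambda_1}.$$
Thus $df(E)\leq\Lambda_1e^{\Lambda_1}\leq e$, which means that $|E|\geq d/e-e/d$.

\emph{Proof of (ii).} The second inclusion follows from Proposition \ref{prop:upper}, Theorem \ref{thm:main} and symmetry. For the first, by (i) and symmetry it suffices to rule out $d/3\leq E\leq d+1-L/d$, where $L$ is a large absolute constant and $d$ is large compared with $L$.

Write $h=-g$ and $h_i=-g_i$, so that $h=1/(E-\sum_ih_i)$. Let $I=[0,2/E]$ and
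$$\alpha=d\,\dE[F(h);h\in I],\quad\beta=d\,\dE[F(h);h\notin I],\quad X=\sum_ih_i\IND_{h_i\in I},\quad Y=\sum_i|h_i|\IND_{h_i\notin I}.$$
Then $\alpha+\beta\leq1$, and $X,Y$ are independent. If $X,Y\leq E/4$, then $h\in I$ and $F(h)\geq f(E-X)f(Y)$. Therefore
$$\alpha\geq d\,\dE[f(E-X);X\leq E/4]\;\dE[f(Y);Y\leq E/4].$$

We bound the two expectations. We have $\dE X\geq\alpha$ and $\dE X^2\leq C$. If $X\leq E/4$, then $f(E-X)\geq1/E+X/E^2-C/E^3$. If $X>E/4$, then $1/E+X/E^2\leq20X^2/E^3$. So the first expectation is at least $1/E+\alpha/E^2-C/E^3$.

As in (i), $\dE f(Y)\geq e^{-\beta}$. Hence $\dP(Y>E/4)\leq2\dE(1-f(Y))\leq2\beta$. So the second expectation is at least
$$e^{-\beta}-\frac{8\beta}E\geq\omega:=1-\beta+\frac{\beta^2}3-\frac{8\beta}E\in[1/4,1].$$
We have obtained
\begin{equation}\label{eq:alpha}
\alpha\geq\frac dE\Big(1+\frac\alpha E-\frac C{E^2}\Big)\omega.
\end{equation}
As $E\leq d+1$, this first gives $\alpha\geq1-\beta-C/d$. We insert this bound in the right-hand side of \eqref{eq:alpha}. For $E\leq d+1-L/d$ we have $d(E+1)/E^2\geq1+L/(2d^2)$, so
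$$\alpha\geq\Big(1+\frac L{2d^2}-\frac{C\beta}d-\frac C{d^2}\Big)\omega.$$
It follows that
$$\alpha+\beta-1\geq\frac{\beta^2}3-\frac{C\beta}d+\frac{L/8-C}{d^2}.$$
If $L$ is large, the right-hand side is positive for every $\beta$. This contradicts $\alpha+\beta\leq1$. \qed

\subsection{Proof of Theorem \ref{thm:bin}}

Let $h_1,\ldots,h_K$ be iid, equal to a copy of $g$ with probability $p$ and to $0$ otherwise, and let $S=\sum_jh_j$. Then $E+S$ has the law of $-1/g$, and each $E+S-h_j$ has the law of $w_0$. Put $V=\dE F(g)=\dE f(E+S)$ and $\omega=\dE f(h_1)$. Note that $K\geq d$ is large.

We first show that $\omega\geq c$. We may assume $\omega\leq1/8$. Since $f(3)>1/4$, we have $\dP(|h_1|\leq3)\leq4\omega$. Hence
\begin{equation}\label{eq:conc}
\dP(|E+S|<1/3)=\dP(|g|>3)\geq1-4\omega\geq1/2.
\end{equation}
The Kolmogorov-Rogozin inequality \cite[Chapter III]{Petrov} states that
$$\sup_I\dP(S\in I)\leq C\Big(K\big(1-\sup_I\dP(h_1\in I)\big)\Big)^{-1/2},$$
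where the suprema are over intervals of length one. So some such interval $I$ has $\dP(h_1\notin I)\leq C/K$, and it must meet $\{|x|>3\}$. With probability at least $e^{-2C}$, all the $h_j$ lie in $I$, and then $|S|\geq2K>|E|+1$. Comparing with \eqref{eq:conc}, we get $4\omega\geq e^{-2C}$.

Next, \eqref{eq:f} gives $f(E+S-h_j)\geq f(E+S)f(h_j)$. Let $\bar f=K^{-1}\sum_jf(h_j)$. Averaging over $j$, we obtain $\dE[f(E+S)\bar f\,]\leq\dE f(w_0)\leq1/d$. By Chebyshev's inequality, $\dP(\bar f<\omega/2)\leq C/K$. Therefore $V\leq2/(\omega d)+C/K\leq C/d$, so $pV\leq C/K$. Finally, by \eqref{eq:f},
$$\frac1d\geq\dE f(w_0)\geq f(E)(1-pV)^{K-1}\geq\frac c{1+|E|}.$$
For large $d$ this forces $|E|>cd/2$, which proves the theorem. \qed

\end{document}
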